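# The Complexity Transition of Counting in Random 2-SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of counting the satisfying assignments of a uniformly random 2-SAT formula with $n$ variables and $\lfloor\alpha n\rfloor$ clauses. For $\alpha\le 1/2$ and for $\alpha>1$, this can be done in polynomial time with high probability. We prove that for every $1/2<\alpha<1$ the random problem is as hard as the worst case. Namely, an oracle that returns the count on nine formulas out of ten, even with relative error $\exp(-n^\delta)$, allows every function in #P to be computed in randomized polynomial time. The two phase transitions of the formula are thus the boundaries of its hard phase, for all polynomial-time algorithms. For random $k$-SAT with $k\ge3$, we show that hardness sets in at $\alpha=1/(k(k-1))$, under quasi-polynomial reductions.

## 1. Introduction and Statement of Results

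Much of the interest in the phase transitions of random combinatorial problems comes from the belief that they separate easy instances from hard ones. This belief motivated Bollobás, Borgs, Chayes, Kim and Wilson [BBCKW01], who determined the scaling window of random 2-SAT and noted how little was understood about what makes a random instance hard.

The probabilistic side of the subject is now well developed. The threshold of random $k$-SAT was determined for large $k$ by Ding, Sly and Sun [DSS22]. Its existence for every $k$ was proved by Carenini [Car26], and the number of clauses at which satisfiability fails has variance of order $n$ for $k\ge 3$ [OAI26].

On the computational side, the known lower bounds concern restricted methods, such as resolution [CS88] and low-degree polynomials [BH21]. To address all efficient algorithms, one would like a reduction from a worst-case problem. For problems in NP there are serious barriers to this [BT06].

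For counting problems the barriers do not apply. Counting the solutions of a 2-SAT formula is #P-complete [Val79], and Lipton [Lip91] showed that the permanent over a large finite field is hard on average. Related reductions are known for the Sherrington–Kirkpatrick partition function [GK21] and, in the fine-grained setting, for counting cliques in random graphs [BBB19]. These arguments need either inputs drawn from a large range or a polynomial of small degree. A sparse random formula offers neither.

For random 2-SAT, the exponential growth rate of the number of solutions was predicted by Monasson and Zecchina [MZ96] and established by Achlioptas et al. [AC+21]. Its fluctuations were found by Chatterjee et al. [CC+24]. Closest to our question, de Colnet, Laarman and Lee [CLL26] showed that ordered binary decision diagrams for these formulas have polynomial size for $\alpha<1/2$ and $\alpha>1$, and exponential size in between. We prove that the same pattern holds for arbitrary algorithms, under a worst-case assumption. To our knowledge, this is the first worst-case to average-case reduction for random $k$-SAT with fixed $k$ and a linear number of clauses.

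To state the results, let $F_{n,m}$ be a uniformly random set of $m$ distinct clauses on $n$ variables, each clause involving $k$ distinct variables. Throughout, $m=\lfloor\alpha n\rfloor$ with $\alpha$ a fixed positive rational. Let $Z(F)$ be the number of satisfying assignments of $F$. A *$\delta$-oracle* is a possibly randomized map $\mathcal O$ from formulas to rationals of polynomial length such that, for all large $n$,
$$
\mathbb P\Big(|\mathcal O(F_{n,m})-Z(F_{n,m})|\le e^{-n^\delta}Z(F_{n,m})\Big)\ge \tfrac9{10}.
$$

Our main result is the following.

**Theorem 1.1.** *Let $k=2$.*

*(i) If $\alpha\le1/2$ or $\alpha>1$, a polynomial-time algorithm computes $Z(F_{n,m})$ with probability tending to one.*

*(ii) If $1/2<\alpha<1$ and $\delta>0$, then every function in #P can be computed in randomized polynomial time with access to any $\delta$-oracle.*

Part (i) follows from classical facts. Part (ii) is new even for oracles that count exactly.

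**Corollary 1.2.** *Let $k=2$ and $\alpha\neq1$. Suppose that some function in #P cannot be computed in randomized polynomial time, as is the case if $\mathrm{NP}\not\subseteq\mathrm{BPP}$. Then $Z(F_{n,m})$ can be computed in randomized polynomial time, with probability at least $9/10$ for all large $n$, if and only if $\alpha\notin(1/2,1)$.*

The density $1/2$ is where the formula acquires a giant component. The same transition marks the onset of hardness for longer clauses.

**Theorem 1.3.** *Let $k\ge3$.*

*(i) If $k(k-1)\alpha<1$, a polynomial-time algorithm computes $Z(F_{n,m})$ with probability tending to one.*

*(ii) If $1<k(k-1)\alpha<2$ and $\delta>0$, then every function in #P can be computed on inputs of length $t$ in randomized time $\exp(O(\log^3t))$, with access to any $\delta$-oracle.*

**Remark 1.4.** These results concern counting, and say nothing about finding a solution. We do not treat $\alpha=1$ for $k=2$, or satisfiable densities $\alpha\ge2/(k(k-1))$ for $k\ge3$.

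The paper is organized as follows. Section 2 describes how to represent a network of matrices inside a formula. Section 3 states our three main estimates and explains the strategy. Section 4 deduces Theorem 1.1 from these estimates, which are proved in Sections 5–7. Section 8 treats $k\ge3$; until then $k=2$. Appendix A passes from independent clauses to a fixed number of clauses, and Appendix B proves an interpolation lemma.

## 2. The Network Representation

A *network* is a graph $\Gamma$ with oriented edges and a real $2\times2$ matrix $W_e$ on each edge. Rows and columns are indexed by $\{0,1\}$. Its value is
$$
\operatorname{val}(W)=\sum_{\sigma\in\{0,1\}^{V(\Gamma)}}\ \prod_{e=aa'}W_e(\sigma_a,\sigma_{a'}).
$$
We write $s$ for the number of edges, and $\|\cdot\|$ for the largest absolute entry of a matrix or vector. We call $\Gamma$ *$\ell$-subdivided* if it arises from a simple graph, with all degrees between 1 and 5, by replacing every edge with a path of $\ell$ edges.

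### Counters

A tree formula with a root variable has *weights* $(w_0,w_1)$ if exactly $w_i$ of its solutions give the root the value $i$.

**Lemma 2.1.** *For $0\le N<2^J$ there is a tree formula with $4J$ clauses and weights $2^J(1,x(N))$, where*
$$x(N)=2^{J+1}-1+3N.$$
*Only its signs depend on $N$.*

*Proof.* Start with a single variable, which has weights $(1,1)$. Joining the root $y$ to a new leaf $z$ by $y\vee z$ doubles $w_1$, and joining it by $\bar y\vee z$ doubles $w_0$. Joining it to a new root $y'$ by $y'\vee\bar y$ gives weights $(w_0,w_0+w_1)$.

For each of the $J$ binary digits $\epsilon$ of $N$, most significant first, perform four operations: double $w_{1-\epsilon}$, pass to a new root, double $w_\epsilon$, and double $w_1$. Together they double $w_0$ and replace the ratio $x=w_1/w_0$ by $2x+1+3\epsilon$. ∎

We call this formula a *counter*.

### The planted formula

Given an $\ell$-subdivided graph $\Gamma$ and integers $J,r$, we build a formula $H$. Each vertex of $\Gamma$ is a variable. Each edge $e=aa'$ becomes a path
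$$a,\ y_1,\dots,y_{r-1},\ u_1,u_2,u_3,\ a'.$$
The first $r$ edges of the path carry clauses whose signs will be random. They form the *link* of $e$. The last three edges carry the clauses $u_1\vee\bar u_2$, $\bar u_2\vee u_3$ and $u_3\vee\bar a'$. Their truth tables are $L$, $U$ and $L$, where
$$
L=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad U=\begin{pmatrix}1&1\\0&1\end{pmatrix}.
$$
At each $u_i$ we attach two counters, one rooted at the literal $\bar u_i$ and the other at $u_i$. The contents of all the counters form a vector $\mathbf N\in\{0,\dots,2^J-1\}^{6s}$.

The variables $y_j$ are *open*, and all other variables of $H$ are *closed*. Clauses outside the links are *fixed*. The fixed clauses join the closed variables into trees, which we call *clusters*. There is one cluster for each vertex of $\Gamma$. Each has at most $\kappa=140J$ variables and meets at most five links. All degrees in $H$ are at most 8.

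A *placement* is an injection of the variables of $H$ into the $n$ variables, together with signs for the link clauses. Choose a placement uniformly at random. Then add a uniformly random set $B$ of further clauses, none containing a closed variable, to bring the total to $m$. We regard $B$, the *bulk*, as a formula on the variables that are not closed. Neither the placement nor $B$ depends on $\mathbf N$. We denote the resulting formula by $F(\mathbf N)$.

For $\mathbf x\in\mathbb R^{6s}$, arrange the six coordinates belonging to $e$ into diagonal matrices $D_1,D_2,D_3$, and put
$$T_e(\mathbf x)=D_1LD_2UD_3L.$$
For a solution $\sigma$ of $B$, let $M_e(\sigma)$ be the truth table of the link of $e$ as a function of $(a,u_1)$, with the open variables set by $\sigma$. Define
$$
P(\mathbf x)=\sum_{\sigma\text{ satisfying }B}\operatorname{val}\big((M_e(\sigma)T_e(\mathbf x))_e\big).\tag{2.1}
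$$
This polynomial is homogeneous of degree $3s$. Summing over the closed variables and using Lemma 2.1, we get
$$
Z(F(\mathbf N))=4^{3sJ}P(x(\mathbf N)),\tag{2.2}
$$
where $x(\cdot)$ is applied to each coordinate.

## 3. Strategy of the Proof

### 3.1. Main estimates

For a Boolean circuit $\mathcal C$, let $\operatorname{gap}(\mathcal C)=\sum_x(-1)^{\mathcal C(x)}$. Our first estimate encodes the sign of this number in a network that tolerates errors on all of its edges at once.

**Theorem 3.1.** *Fix $\ell$. Given a sufficiently large circuit $\mathcal C$ with $\operatorname{gap}(\mathcal C)\ne0$, one can construct in polynomial time an $\ell$-subdivided network $W$ with the following properties. Its number of edges $s$ is at least the size of $\mathcal C$, and its entries are integers with $\|W_e\|\le2$. Whenever $\|W'_e-W_e\|\le s^{-2}$ for every $e$,*
$$\operatorname{sgn}(\operatorname{gap}(\mathcal C))\cdot\operatorname{val}(W')\ge 1/3.$$

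For the other two estimates, fix $1/2<\alpha<1$ and assume that
$$
J\ge\ln s,\qquad r=C_1\kappa,\qquad n=2^{C_2r},\qquad \ell=C_1C_2.\tag{3.1}
$$
Here $C_1$ and $C_2$ are any integer constants that are sufficiently large in terms of $\alpha$. Limits are taken as $s\to\infty$. Note that $s\le e^r$, and that the number $v$ of variables of $H$ satisfies $v\le3sr\le e^{2r}$.

**Theorem 3.2.** *The total variation distance between $F(\mathbf N)$ and $F_{n,m}$ tends to zero, uniformly in $\mathbf N$.*

**Theorem 3.3.** *There is a constant $A$, depending only on $\alpha$, with the following property. Let $W$ be a network on $\Gamma$ with integer entries and $\|W_e\|\le2$. With probability $1-o(1)$, the bulk is satisfiable, and one can compute in time polynomial in $n$ a rational vector $\mathbf x^*$ such that:*

*(i) $\|\mathbf x^*\|\le e^{Ar}$;*

*(ii) if $\|\mathbf x-\mathbf x^*\|\le e^{-Ar}$, then $P(\mathbf x)/Z(B)$ is a convex combination of values $\operatorname{val}(W')$ with $\|W'_e-W_e\|\le s^{-2}$ for all $e$.*

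### 3.2. Heuristics

The two ends of the interval $(1/2,1)$ enter for different reasons. In a random formula, a prescribed cluster is rare by a factor $e^{-O(\kappa)}$, and closing a cycle costs a factor $1/n$. On the other hand, about $(2\alpha)^r$ paths of length $r$ leave a typical variable. When $\alpha>1/2$, long links therefore pay for both the clusters and the cycles, and $H$ goes unnoticed.

The price is that a link transmits very little, and what it transmits depends on the bulk. When $\alpha<1$ this dependence is local. We can then compute the matrix of the link and use $T_e$ to invert it.

The inverse requires negative weights, and more digits than a counter can hold. We obtain both by extrapolating $P$ along a curve. The remaining errors are only polynomially small, and Theorem 3.1 absorbs them.

## 4. Hardness of Counting

In this section we deduce Theorem 1.1 from Theorems 3.1–3.3. Interpolation with gadgets is a standard tool for worst-case counting problems [Val79, Vad01]. Its use along a random curve, with correction of wrong answers, goes back to [Lip91, GS92]. We need the following form of Berlekamp–Welch decoding, proved in Appendix B. Other versions that tolerate noise appear in [BFLL21].

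**Lemma 4.1.** *Let $G=100(d+1)$ and $b\ge1$. Let $u_0,u_1,\dots,u_G$ be rationals in $[-b,b]$, with $u_1,\dots,u_G$ at mutual distance at least $1/b$. Let $Q$ be a real polynomial of degree at most $d$. Suppose that rationals $y_1,\dots,y_G$ satisfy $|y_i-Q(u_i)|\le\xi$ for all but at most $0.49G$ indices.*

*Then from the $u_i$ and $y_i$ alone one can compute, in polynomial time, a number within $3K^3\xi$ of $Q(u_0)$, where $K=G(2b^2)^G$.*

*Proof of Theorem 1.1(ii).* It suffices to find the sign of a nonzero $\operatorname{gap}(\mathcal C)$ with probability at least $0.55$. Indeed, repetition makes the error exponentially small. Moreover, suppose a circuit on $t$ inputs accepts $X$ of them, and let $0\le Y<2^t$. With two more inputs and a comparator, we can form a circuit that accepts exactly $2X+2^{t+1}-2Y-1$ inputs. Its gap is $-2(2X-2Y-1)\neq0$. Binary search on $Y$ then determines $X$, and computing $X$ is #P-complete.

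*Parameters.* Fix $C_1$ and $C_2\ge5/\delta$, and let $W$ be the network of Theorem 3.1 with $\ell=C_1C_2$. Put
$$
A'=\lceil 840AC_1\rceil,\quad q=2A'+4,\quad d=3sq,\quad G=100(d+1),\quad b=G^q,\quad J=\lceil3\log_2b\rceil .
$$
Define $r$ and $n$ by (3.1). Then $r=O(\log s)$, so $n$ is polynomial in $s$. Also $n^\delta\ge s^3$. Since $J\le6\ln b$, we have $e^{Ar}\le b^{A'}$.

*The curve.* Sample the placement and the bulk, and compute $\mathbf x^*$. If this fails, take $\mathbf x^*=0$. Let $\Lambda=b^{A'+4}$. The integer nearest to $\Lambda x_i^*/3$ has absolute value less than $b^{q+1}$. It therefore equals $a_i(b)$ for an integer polynomial $a_i$ of degree at most $q$, with coefficients less than $b$ in absolute value.

Choose $\rho_1,\dots,\rho_{6s}$ independently and uniformly from $\{0,\dots,2^J-1\}$, and set
$$
N_i(u)=\rho_i+a_i(u),\qquad Q(u)=P(x(\mathbf N(u))).
$$
Then $Q$ has degree at most $d$. We have
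$$|x(N_i(b))-\Lambda x^*_i|\le5\cdot2^J+2\le b^4,$$
so $x(\mathbf N(b))/\Lambda$ is within $b^{-A'}\le e^{-Ar}$ of $\mathbf x^*$. By homogeneity and Theorems 3.1 and 3.3, with probability $1-o(1)$,
$$
\operatorname{sgn}(\operatorname{gap}(\mathcal C))\cdot Q(b)\ge Z(B)/3>0.\tag{4.1}
$$

*The queries.* For $u=1,\dots,G$, query the oracle on $F(\mathbf N(u)\bmod 2^J)$, and let $y_u$ be the answer divided by $4^{3sJ}$. For each $u$, the vector $\mathbf N(u)\bmod2^J$ is uniform and independent of the placement and the bulk. By Theorem 3.2, the answer is accurate with probability at least $0.9-o(1)$.

Since $|a_i(u)|\le(q+1)b^2$, reduction modulo $2^J$ changes $\mathbf N(u)$ with probability at most $6s(q+1)/b=o(1)$. Suppose that it does not, and that the answer is accurate. Then (2.2) and the bound $Z(F(\mathbf N))\le2^vZ(B)\le e^{s^2}Z(B)$ give
$$
|y_u-Q(u)|\le \xi:=e^{s^2-s^3}Z(B).
$$
By Markov's inequality, this holds for all but $0.49G$ values of $u$, except with probability $0.1/0.49+o(1)$.

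Now apply Lemma 4.1 with $u_0=b$. Since $\ln K=O(s\log s)$, we obtain $Q(b)$ to within $e^{2s^2-s^3}Z(B)$. By (4.1), this determines the sign of the gap. ∎

*Proof of Theorem 1.1(i).* For $\alpha>1$, the formula is unsatisfiable with high probability [CR92, Goe96], and this can be checked in linear time [APT79].

Let $\alpha\le1/2$. Given its number of edges, the simple graph underlying the formula is uniformly distributed, and it has at most $n/2$ edges. The largest cyclomatic number of a component of such a graph is bounded in probability [ŁPW94]. So, with high probability, every component becomes a forest after at most $\log_2n$ variables are deleted. We try all values of these variables and count the solutions of each forest by dynamic programming. ∎

## 5. Networks that Tolerate Errors

In this section we prove Theorem 3.1. We combine the encoding of circuits by cubic polynomials (see [BMS16]) with secret sharing, as used in private circuits [ISW03]. The expansion over sets of faulty edges is in the spirit of quantum fault tolerance [AB08].

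### The construction

Write $\mathcal C$ with AND and NOT gates. For each gate $g$ introduce two variables $w_g$ and $h_g$. Let $p_g$ be the polynomial over $\mathbb F_2$, of degree at most two, that $g$ computes from its input wires. Put
$$f=w_{\rm out}+\sum_gh_g(w_g+p_g).$$
Summing over the $h_g$ shows that $\sum(-1)^f$ is a positive multiple of $\operatorname{gap}(\mathcal C)$. The polynomial $f$ has degree at most three and no constant term. Call its variables $x_1,\dots,x_\nu$, and let $\beta=2^{-\nu}\sum(-1)^f$. Then $|\beta|\ge2^{-\nu}$.

Let $D=7\nu^2+1$. Write each $x_i$ as the sum of $D$ new variables, its *shares*. Expanding $f$ gives a polynomial $\tilde f(y)$ in the $\nu D$ shares. It is a sum of polynomially many monomials $yy'y''$, where we repeat a factor if necessary.

Represent each share by a square grid, with side greater than $\nu$ and with the identity matrix on every edge. Represent each monomial by a *hub*, a vertex joined to one vertex in the grid of each of its three factors. We take the grids large enough that no grid vertex is used twice. The three edges leaving a hub carry the matrices
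$$U,\qquad U,\qquad \begin{pmatrix}1&1\\0&-2\end{pmatrix}.$$
Summing over the value of the hub gives $1-2yy'y''=(-1)^{yy'y''}$. Hence the network has value $2^{\nu D}\beta$. Let $s_0$ be its number of edges.

### The effect of errors

Perturb every entry by at most $\eta=1/(32s_0)$. The value becomes $\sum_EV_E$, summed over all sets $E$ of edges. Here $V_E$ is the value obtained by using the perturbation on the edges of $E$ and the original matrices elsewhere.

**Lemma 5.1.** *For every $E$, we have $|V_E|\le2^{\nu D}(8\eta)^{|E|}$. If $|E|\le\nu$, then $|V_E|\le2^{\nu D}|\beta|(8\eta)^{|E|}$.*

*Proof.* Only configurations that are constant on the components of the grids minus $E$ contribute. There are at most $\nu D+|E|$ such components. A hub that meets no edge of $E$ contributes $\pm1$. A hub that meets $j\ge1$ such edges contributes at most $4\eta^j$ in absolute value. This proves the first bound.

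Now let $|E|\le\nu$. In each grid, the rows and columns containing no edge of $E$ all lie in one component, which we call the main one. The other components number at most $|E|$ in total. They contain at most $\nu^2$ vertices, since each such vertex lies in both a row and a column that contain edges of $E$. Describe a configuration by its values $y$ on the main components and $z$ on the others.

Call a hub *affected* if it meets $E$ or is adjacent to a vertex outside the main components. Let $S$ consist of the shares whose grids contain an edge of $E$, together with the factors of the affected hubs. Then
$$|S|\le\nu+3(\nu+\nu^2)<D.$$
For fixed $z$, the weight summed over the hubs has the form $(-1)^{\tilde f(y)}g_z(y_S)$, with $|g_z|\le(4\eta)^{|E|}$.

Every $x_i$ has a share outside $S$. Hence, for uniform $y$, the vector $(x_1,\dots,x_\nu)$ is uniform and independent of $y_S$. It follows that
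$$\mathbb E\big[(-1)^{\tilde f(y)}g_z(y_S)\big]=\beta\,\mathbb E g_z(y_S).$$
Summing over the at most $2^{|E|}$ values of $z$ proves the second bound. ∎

*Proof of Theorem 3.1.* We have $\sum_{|E|=j}(8\eta)^{j}\le4^{-j}$. By Lemma 5.1, the perturbed value differs from $2^{\nu D}\beta$ by at most
$$
2^{\nu D}\big(|\beta|/3+4^{-\nu}/3\big)\le\tfrac23\,2^{\nu D}|\beta|.
$$
It therefore has the sign of $\beta$, and absolute value at least $1/3$.

Finally, replace each edge by a path of $\ell$ edges, one carrying the original matrix and the others the identity. Then $s=\ell s_0$. Perturbing each of these matrices by $s^{-2}$ changes their product by $O_\ell(s^{-2})$, which is less than $\eta$ for large $s$. ∎

## 6. Second Moment of the Planted Formula

In this section we prove Theorem 3.2 by bounding a likelihood ratio. A similar method is used for planted trees in [MST19].

It is convenient to work with $F_{n,p}$, in which each clause is present independently with probability $p=m/(2n(n-1))$. For a placement $\pi$, let $\mathcal E_\pi$ be the event that all clauses of the placed copy of $H$ are present and no other clause contains one of its closed variables. Averaging over placements, put
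$$
\mathcal L=\mathbb E_\pi\big[\mathbf 1_{\mathcal E_\pi}/\mathbb P(\mathcal E_\pi)\big].
$$
Then $\mathbb E\mathcal L=1$. By Appendix A, Theorem 3.2 follows from the next lemma.

**Lemma 6.1.** *Uniformly in $\mathbf N$, we have $\mathbb E\mathcal L^2\le1+O(n^{-0.9})$.*

*Proof.* Take independent placements $\pi$ and $\pi'$. Suppose that $t$ clauses are required by both, and that $z$ variables are closed in both. At most $4nz+4v^2$ clauses are forbidden by both, so
$$
\frac{\mathbb P(\mathcal E_\pi\cap\mathcal E_{\pi'})}{\mathbb P(\mathcal E_\pi)\mathbb P(\mathcal E_{\pi'})}\le p^{-t}e^{3z+3v^2/n}.
$$

The overlap of the two injections is a partial injection $\psi$ from the variables of the second copy to those of the first. A given $\psi$ defined on $i$ variables occurs with probability at most $(n-v)^{-i}$.

Suppose $\psi$ maps an edge $e$ to an edge. If $e$ is a link edge, the signs agree with probability $1/4$, independently for different edges. So, on averaging over the signs, $e$ contributes to $p^{-t}$ a factor of at most $1+w_e$. Here $w_e=1/(4p)$ for a link edge and $w_e=1/p$ for a fixed edge. Expanding the product of these factors and splitting into connected components gives
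$$
\mathbb E\mathcal L^2\le\exp\Big(\frac{3v^2}n+\sum_{(S,\psi)}(n-v)^{-v(S)}e^{3z(S)}\prod_{e\in S}w_e\Big).\tag{6.1}
$$
The sum is over nonempty connected subgraphs $S$ of $H$ and embeddings $\psi:S\to H$. We write $v(S)$ for the number of vertices of $S$, and $z(S)$ for the number of closed ones.

*The size of a term.* Let $S$ have $j$ edges and cyclomatic number $\gamma$, so that $v(S)=j+1-\gamma$. Since $S$ is connected and links have length $r$, it meets at most $1+j/r$ clusters. Hence $z(S)\le\kappa(1+j/r)$, and the same bound holds for $\psi(S)$. The number of fixed edges of $S$ is at most $z(S)$. Since clusters are trees and $\Gamma$ is $\ell$-subdivided, $\gamma\le j/(\ell r)$. Finally, $4p(n-v)\to2\alpha$. The term is therefore at most
$$
\frac2n\,n^{j/(\ell r)}\,(2\alpha-o(1))^{-j}\,(4e^3)^{\kappa(1+j/r)}.\tag{6.2}
$$

*The number of terms.* If $S$ meets no cluster, it is a path within a link, and there are at most $v$ choices. Otherwise, choose a cluster that it meets and explore from there. For each cluster reached, record the part of the cluster lying in $S$, and how far $S$ extends along each of the at most five incident links. These data determine $S$. So there are at most
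$$v\,(4^\kappa(r+1)^5)^{1+j/r}$$
choices.

To specify $\psi$, place a root in one of $v$ ways and explore $S$ outward. At the root, and at each vertex whose image is closed, there are at most $8!$ ways to continue. At every other vertex the image has degree two, and the continuation is forced.

Since $r+1\le2^\kappa$ for large $s$, there is an absolute constant $C$ such that the sum in (6.1) is at most
$$
\frac{v^2C^\kappa}{n}\sum_{j\ge0}\Big(\frac{C^{\kappa/r}\,n^{1/(\ell r)}}{2\alpha-o(1)}\Big)^j .
$$
By (3.1), the numerator inside the sum is $(2C)^{1/C_1}$. This is less than $2\alpha$ for large $C_1$, because $\alpha>1/2$. The series is then bounded, and $v^2C^\kappa\le e^{5r}\le n^{0.1}$ for large $C_1$ and $C_2$. ∎

## 7. Transmission along the Links

In this section we prove Theorem 3.3. Consider the random tree formula in which each variable has a Poisson$(2\alpha)$ number of child clauses. Each clause leads to a new variable and has uniformly random signs. Cut the tree at depth $R$.

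Let $f$ be the probability that the root is true in a uniformly random solution. Let $f^\tau$ be the same probability conditioned on a feasible assignment $\tau$ at depth $R$. Achlioptas et al. [AC+21] proved that the influence of $\tau$ vanishes as $R\to\infty$. We need an exponential rate, and the averaging over signs below is borrowed from their work.

**Lemma 7.1.** *There are $c,C>0$, uniform for $\alpha$ in compact subsets of $(0,1)$, such that for all $R$:*

*(i) $\mathbb E\,(f(1-f))^{-c}\le C$;*

*(ii) $\mathbb P(\max_\tau|f^\tau-f|>e^{-cR})\le Ce^{-cR}$.*

*Proof.* For a literal $y$, let $I(y)$ be the set of literals that it implies through descending clauses, including $y$ itself. Its size is at most the total progeny of a Poisson$(\alpha)$ branching process, and so has an exponential tail.

Setting all literals in $I(y)$ true maps solutions of the subtree of $y$ to solutions in which $y$ is true. This map is at most $2^{|I(y)|}$-to-one. Hence $y$ is true with probability at least $2^{-|I(y)|}$ in its subtree, which proves (i). The bound also holds given $\tau$, provided $I(y)$ does not reach depth $R$.

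For (ii), let $R_1=\lfloor\epsilon R\rfloor$ and $h=R-R_1$. The expected number of variables at depth $R_1$ is at most $2^{R_1}$. So, for small $\epsilon$, except with probability exponentially small in $R$, every literal at depth $R_1$ has $|I(y)|\le h$. On this event, its log-odds $\lambda(y)$ of being true in its subtree lie in $[-h,h]$ for every feasible $\tau$.

Put $\varphi(\lambda)=\ln(1+e^{-\lambda})$, which is minus the logarithm of the probability with log-odds $\lambda$. Above depth $R_1$,
$$
\lambda(y)=\sum_{y\vee w}\varphi(\lambda(w))-\sum_{\bar y\vee w}\varphi(\lambda(w)),\tag{7.1}
$$
with sums over child clauses. Start with the interval $[-h,h]$ at depth $R_1$, and propagate intervals $[\lambda^-,\lambda^+]$ upward through (7.1), without conditioning on the event above.

The width of the interval at a variable is the sum of $\varphi(\lambda^-(w))-\varphi(\lambda^+(w))$ over its child clauses. Negating $w$ replaces its interval by $[-\lambda^+,-\lambda^-]$, and $\varphi(-\lambda)-\varphi(\lambda)=\lambda$. The average of a summand over the sign of $w$ is therefore exactly half the width at $w$. So each level multiplies the expected width by $2\alpha\cdot\frac12=\alpha$, and the expected width at the root is $2h\alpha^{R_1}$.

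Since $f$ is an average of the $f^\tau$, part (ii) follows from Markov's inequality. ∎

*Proof of Theorem 3.3.* Up to $o(1)$ in total variation, the bulk is a uniformly random formula, independent of the link signs, whose density tends to $\alpha$. It is satisfiable with high probability [CR92, Goe96].

We shall take $R=\lceil(A_0+4)r/c\rceil$, with $A_0=A_0(\alpha)$ defined below. Consider the balls of radius $R$ in $B$ around the open variables. Their expected total size is $O(v2^R)$, which is at most $n^{0.2}$ for large $C_2$. The usual breadth-first exploration thus couples them, with probability $1-o(1)$, to disjoint independent copies of the tree above. For each open variable $y$, we compute its root probability $f_y$ exactly by recursion on its ball.

Let $C^{(1)},\dots,C^{(r)}$ be the truth tables of the clauses in the link of $e$, and define
$$
M_e=C^{(1)}\operatorname{diag}(1-f_{y_1},f_{y_1})\,C^{(2)}\cdots\operatorname{diag}(1-f_{y_{r-1}},f_{y_{r-1}})\,C^{(r)}.
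$$
Each entry of $M_e$ is the probability that the link is satisfied when its open variables are set independently with these marginals. Each $C^{(j)}$ has determinant $\pm1$, so
$$|\det M_e|=\prod_jf_{y_j}(1-f_{y_j}).$$
By Lemma 7.1(i) and Markov's inequality, there is $A_0(\alpha)$ such that this determinant is at least $e^{-A_0r}$, except with probability $e^{-2r}$. Hence, with high probability, $\|M_e^{-1}\|\le e^{A_0r}$ for every $e$.

Now take a uniformly random solution of $B$. Condition on its values $\tau$ at all variables at distance at least $R$ from every open variable. The open variables are then independent, with marginals $f_y^\tau$. Defining $M_e^\tau$ with these marginals, we obtain from (2.1) the exact identity
$$
P(\mathbf x)/Z(B)=\mathbb E_\tau\operatorname{val}\big((M_e^\tau T_e(\mathbf x))_e\big).\tag{7.2}
$$
By Lemma 7.1(ii) and a union bound, with high probability
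$$
\|M_e^\tau-M_e\|\le re^{-cR}\quad\text{for all }e\text{ and all feasible }\tau.\tag{7.3}
$$

It remains to choose $\mathbf x^*$. For each $e$, obtain a matrix $Y$ from $M_e^{-1}W_eL^{-1}$ by replacing each entry of absolute value less than $s^{-3}$ with $s^{-3}$. Then $Y=D_1LD_2UD_3$, where
$$
D_1=\operatorname{diag}\Big(1,\frac{Y_{10}}{Y_{00}}\Big),\quad
D_2=\operatorname{diag}\Big(1,\frac{Y_{00}Y_{11}}{Y_{01}Y_{10}}-1\Big),\quad
D_3=\operatorname{diag}(Y_{00},Y_{01}).
$$
These entries form $\mathbf x^*$. Since $s\le e^r$, they are bounded by $e^{A_1r}$ for some $A_1=A_1(\alpha)$. Take $A=2A_1+4$.

If $\|\mathbf x-\mathbf x^*\|\le e^{-Ar}$, then $\|T_e(\mathbf x)-M_e^{-1}W_e\|\le6s^{-3}$. Together with (7.3) and the choice of $R$, this gives
$$
\|M_e^\tau T_e(\mathbf x)-W_e\|\le2re^{-cR}(4e^{A_0r}+1)+12s^{-3}\le s^{-2}.
$$
The theorem now follows from (7.2). ∎

## 8. Longer Clauses

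In this section we prove Theorem 1.3. If $k(k-1)\alpha<1$, then with high probability all components of the formula have $O(\log n)$ variables [SS85]. Exhaustive search in each component proves part (i).

Assume now that $1<k(k-1)\alpha<2$. Constants may depend on $k$. Theorem 3.1 is unchanged, and we go through the other steps in turn.

### The planted formula

Add $k-2$ new variables to each clause of $H$. In a link clause, they are open and have random signs. In a fixed clause, they are closed, they occur positively, and each is the root of a tree formula that we call a *tap*.

A tap is built from a single variable in $J'=\lceil2\log_2s\rceil$ steps. Each step adds a clause containing the old root positively, $k-2$ new leaves, and a new root with either sign. If the old ratio of weights $w_1/w_0$ is $\theta$, the new ratio is
$$
\Big(1-\frac{2^{2-k}}{1+\theta}\Big)^{\pm1}.
$$
These two maps are injective, with ranges in $(1/2,1)$ and $(1,2)$. So the $2^{J'}$ choices of signs give distinct ratios. Their denominators are at most $2^{kJ'}$, so they are at mutual distance at least $2^{-2kJ'}$.

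Give all taps the same ratio $\theta$, and call the resulting formula $F(\mathbf N,\theta)$. Clusters now have at most $\kappa=C_0JJ'$ variables, for a constant $C_0$. We impose (3.1) with this $\kappa$, and still have $v\le e^{2r}$.

Divide $Z(F(\mathbf N,\theta))$ by $4^{3sJ}$ and by the weight $w_0$ of every tap. The result is $Q_{\mathbf N}(\theta)$, where $Q_{\mathbf N}$ is a polynomial of degree at most $d'=(k-2)(24J+3)s$. Setting $\theta=0$ makes all the added literals in fixed clauses false. Hence $Q_{\mathbf N}(0)=P(x(\mathbf N))$, with $P$ defined by (2.1).

### The second moment

Take $p=m/(2^k\binom nk)$. The clauses forbidden by both placements contribute a factor $\exp(O(z+v^2/n))$. Formula (6.1) then holds with other constants, with connected subformulas $S$, and with $w_e=1/(2^kp)$ for link clauses.

Suppose $S$ has $j$ clauses and its incidence graph has cyclomatic number $\gamma$. Then $v(S)=(k-1)j+1-\gamma$. Since $2^kp(n-v)^{k-1}\to k!\alpha$, the bound (6.2) holds with $k!\alpha$ in place of $2\alpha$, and another constant in place of $4e^3$. The subformulas are counted as before.

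To count embeddings, explore $S$ one clause at a time, entering each new clause through a variable already placed. The image of the clause is forced if the image of that variable is open. Suppose also that the clause and its image are link clauses, and that both end variables of the clause lie in other clauses of $S$. A link clause has only two variables of degree greater than one, so the end variables must map to end variables. One of them is already placed, which leaves at most $(k-2)!$ choices.

There are $O(\kappa(1+j/r))$ steps of any other kind, each with $O(1)$ choices. In the geometric series, $2\alpha$ is therefore replaced by
$$k!\alpha/(k-2)!=k(k-1)\alpha>1.$$
This proves Lemma 6.1 and Theorem 3.2, uniformly in $\mathbf N$ and $\theta$.

### The links

The bulk is satisfiable with high probability, since keeping two random literals of each clause gives a random 2-SAT formula of density less than one. In the tree, each variable has Poisson$(k\alpha)$ child clauses, each with $k-1$ new variables. The growth rate is still less than two.

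Define $I(y)$ by following only the first child literal of each relevant clause. Its branching number is $k\alpha/2<1$, so the bounds involving $I(y)$ remain valid. In (7.1), a clause with child literals $w_1,\dots,w_{k-1}$ contributes
$$
-\ln\Big(1-\prod_i(1-e^{-\varphi_i})\Big),\qquad\varphi_i=\varphi(\lambda(w_i)).
$$
The partial derivatives of this expression in the $\varphi_i$ lie in $[0,1]$. Each level thus multiplies the expected width by at most $k(k-1)\alpha/2<1$, and Lemma 7.1 follows.

After averaging over its added variables, a link clause has a matrix with three entries equal to $1$. The fourth is $1-\varpi$, where $\varpi$ is the probability that all its added literals are false. Its determinant is $\pm\varpi$. Hence $|\det M_e|\ge\prod f_y(1-f_y)$, with the product over the fewer than $kr$ open variables of the link. The proof of Theorem 3.3 now applies, with $kr$ in place of $r$ in (7.3).

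### The reduction

Take $A'=\lceil6AC_0C_1J'\rceil$, and define the other parameters as in Section 4. Again $e^{Ar}\le b^{A'}$. Now $q=O(\log s)$, $J=O(\log^2s)$ and $r=O(\log^3s)$, so $n=\exp(O(\log^3s))$.

For each $u$, query $F(\mathbf N(u)\bmod2^J,\theta)$ at $100(d'+1)\le2^{J'}$ distinct ratios $\theta$. Apply Lemma 4.1 to extrapolate to $\theta=0$. Provided that at most 49% of these answers are inaccurate, and that reduction modulo $2^J$ has no effect, this gives $Q(u)$ to within $e^{2s^2-s^3}Z(B)$.

A second application of the lemma gives $Q(b)$ to within $e^{3s^2-s^3}Z(B)$. Applying Markov's inequality twice, the failure probability is at most $0.1/0.49^2+o(1)<0.45$. By (4.1) we obtain the sign of the gap, and part (ii) follows. ∎

## Appendix A. From $F_{n,p}$ to $F_{n,m}$

Conditioned on having $m$ clauses, $F_{n,p}$ is distributed as $F_{n,m}$. This event has probability $\Theta(n^{-1/2})$. Writing $\mathbb E_m$ for the conditional expectation, Lemma 6.1 gives
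$$\mathbb E_m(\mathcal L-1)^2=O(n^{-0.4}).$$

Both $\mathbb P(\mathcal E_\pi)$ and the number of $m$-clause formulas in $\mathcal E_\pi$ are independent of $\pi$. Hence the density of $F(\mathbf N)$ with respect to $F_{n,m}$ is $\mathcal L/\mathbb E_m\mathcal L$. This tends to one in $L^1$, which proves Theorem 3.2. ∎

## Appendix B. Proof of Lemma 4.1

Call $u_1,\dots,u_G$ the nodes. We use the following consequence of Lagrange's formula. If a polynomial of degree at most $i<G$ is bounded by $\zeta$ at $i+1$ nodes, then it is bounded by $K\zeta$ on $[-b,b]$.

Let $t=0.49G$. Among polynomials $E$ and $V$ with
$$\deg E\le t,\qquad\deg V\le d+t,\qquad\max_i|E(u_i)|=1,$$
minimize $\max_i|y_iE(u_i)-V(u_i)|$. This takes one linear program for each choice of a node at which $E=1$. The minimum is at most $\xi$, as we see by taking $E$ to vanish at the inaccurate nodes and $V=EQ$.

For a minimizing pair, $|V-EQ|\le2\xi$ at the accurate nodes. There are at least $G-t\ge d+t+1$ of these, so $|V-EQ|\le2K\xi$ at every node. Consequently
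$$|E(u_i)|\,|y_i-Q(u_i)|\le3K\xi\qquad\text{for every }i.$$

At most $t$ nodes have $|E(u_i)|<1/K$, since otherwise $|E|<1$ at all nodes. We can therefore identify $d+1$ nodes at which $|y_i-Q(u_i)|\le3K^2\xi$. Interpolating through them gives $Q(u_0)$ to within $3K^3\xi$. ∎
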